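\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tm}{t_{\mathrm{mix}}^{(n)}}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
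\DeclareMathOperator{\re}{Re}

\title{Cutoff for mean-field card shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a deck of cards split into a fixed number of stacks of size $n$. Each move exchanges, or removes and reinserts, a bounded number of cards, at positions drawn from positive Lipschitz densities. We assume that removals and insertions have the same law, but assume neither reversibility nor any symmetry. We prove that every irreducible shuffle of this kind has cutoff at time $n\log n\cdot\max\{1/(2\gamma),\max_i\theta_i/q_i\}$. Here $\gamma$ is the spectral gap of a single card, $q_i$ is the smallest rate at which a position of stack $i$ is picked, and $\theta_i$ is $3/4$ or $1$ according to whether or not cards are reinserted into that stack. In particular, the constant $3/4$ of the random-to-random shuffle is universal. As an application, we prove the four conjectures of Goenka, Hermon and Schmid on ordered Bernoulli--Laplace urns and multi-stack random-to-random shuffles.
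\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two basic ways to shuffle $n$ cards are to swap two random cards, and to remove a random card and reinsert it at a random position. The first has cutoff at $\frac12n\log n$, by a theorem of Diaconis and Shahshahani~\cite{DS}. The second has cutoff at $\frac34n\log n$. This was conjectured by Diaconis and proved by Subag~\cite{Sub} (lower bound) and Bernstein and Nestoridi~\cite{BN} (upper bound). Both upper bounds rest on an exact diagonalisation, which is lost when the positions are chosen with general weights or the dynamics is nonreversible.

Goenka, Hermon and Schmid~\cite{GHS} proved cutoff for a nonreversible multi-urn Bernoulli--Laplace model, at a time determined by a single ball. They conjectured similar formulas for the versions of their model that record the order within each urn. In this paper, we determine the cutoff time for a general class of shuffles that contains these ordered models and both classical examples.

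\subsection{Mean-field shuffles}

Fix $d\ge1$, and split a deck of $N=dn$ cards into $d$ stacks of size $n$. The set of positions is $V=[d]\times[n]$. A \emph{move type} consists of a number $r$ of \emph{slots}, stacks $i_1,\dots,i_r\in[d]$, a permutation $\sigma\in S_r$, and a strictly positive Lipschitz function $P$. For $x\in(0,1]^r$, put $z_m(x)=(i_m,\lceil nx_m\rceil)$. There are two kinds of move types.

\begin{itemize}[leftmargin=2em]
\item \emph{Exchanges.} Here $\sigma$ has no fixed points and $P$ is defined on $[0,1]^r$. At rate $P(x)\,\dd x$, the card at $z_m(x)$ is moved to $z_{\sigma(m)}(x)$ for every $m$. Nothing happens if two of these positions coincide.
\item \emph{Insertions.} Here $i_1,\dots,i_r$ are distinct, and $P$ is defined on $[0,1]^r\times[0,1]^r$ and is \emph{balanced}:
\begin{equation}\label{eq:bal}
\int P(x,y)\,\dd y=\int P(y,x)\,\dd y\quad\text{for all }x.
\end{equation}
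At rate $P(x,y)\,\dd x\,\dd y$, the card at $z_m(x)$ is removed and reinserted so that it occupies $z_{\sigma(m)}(y)$, for every $m$. The other cards keep their stacks and their relative order.
\end{itemize}

We write $P(\dd x,\dd y)$ for the rate measure in both cases, with $y=x$ for exchanges. A \emph{mean-field shuffle} is the continuous-time random walk generated by a finite family of move types that does not depend on $n$. We call it \emph{irreducible} if every stack carries a slot and the edges $\{i_m,i_{\sigma(m)}\}$, taken over all types, connect $[d]$. The walk then converges to the uniform distribution on a group $G$. This is the alternating group $A_N$ if all types are exchanges with even $\sigma$, and $S_N$ otherwise. We write $\tm(\varepsilon)$ for its total variation mixing time.

The limiting motion of one card takes place on $\Omega=[d]\times[0,1]$, with Lebesgue measure on each copy of $[0,1]$. Define a kernel $J$ by
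\[
\iint F(\omega,\omega')J(\omega,\omega')\,\dd\omega\,\dd\omega'=\sum_{\text{types}}\sum_{m=1}^r\int F\big((i_m,x_m),(i_{\sigma(m)},y_{\sigma(m)})\big)P(\dd x,\dd y).
\]
It is Lipschitz on each pair of stacks, and its two marginals are equal to one function $a(\omega)=\int J(\omega,\omega')\,\dd\omega'$. Asymptotically, the card at $\omega$ is picked at rate $a(\omega)/n$. The \emph{single card chain} has generator $L=J-a$ on $L^2(\Omega)$. Set
\[
\gamma=\min\{-\re\lambda:\lambda\in\operatorname{spec}(L)\setminus\{0\}\},\qquad q_i=\min_{x}a(i,x),\qquad q=\min_iq_i.
\]
Call $i$ an \emph{insertion stack} if it carries a slot of some insertion type. Put $\theta_i=3/4$ for such stacks and $\theta_i=1$ for the others.

\begin{theorem}\label{thm:main}
For every irreducible mean-field shuffle and every $\varepsilon\in(0,1)$,
\[
\lim_{n\to\infty}\frac{\tm(\varepsilon)}{n\log n}=T,\qquad\text{where}\quad T=\max\Big\{\frac1{2\gamma},\ \max_{i\in[d]}\frac{\theta_i}{q_i}\Big\}.
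\]
In particular, the shuffle exhibits cutoff.
\end{theorem}

The formula says that there are only two obstructions to mixing. One is a macroscopic bias in the position of a typical card. The other is the presence of cards that have never been picked. Without insertions, these cards are fixed points, and a few of them suffice. With insertions, they are displaced by about $\sqrt n$, and about $n^{1/4}$ of them are needed. Note that $\gamma$ is the gap of $L$ itself, which can be much larger than that of its additive reversibilisation.

\subsection{The ordered Bernoulli--Laplace models}

Let $d\ge2$, and let $\mu$ be a distribution on $S_d$ for which $U(i,j)=\mu\{\sigma:\sigma(i)=j\}$ is irreducible. Let $\gamma_U$ be the minimum of $1-\re\lambda$ over the eigenvalues $\lambda\ne1$ of $U$, and let $q_U=\min_i(1-U(i,i))$. In each of the following models from~\cite{GHS}, a permutation $\sigma\sim\mu$ is drawn at rate one, and a uniform card of each stack $i$ is sent to stack $\sigma(i)$.

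In the \emph{multi-stack random-to-random shuffle}, each of these cards is inserted at a uniform position. In its \emph{restricted} version, the stacks fixed by $\sigma$ are left alone. In the \emph{ordered labeled model}, each card takes the position vacated in its new stack. The \emph{ordered balanced model} is the ordered labeled model with $n$ indistinguishable cards of each of $d$ colours.

\begin{theorem}\label{thm:GHS}
For every such $\mu$, these chains exhibit cutoff at time $n\log n$ multiplied by
\begin{enumerate}[label=(\alph*)]
\item $\max\{1/(2\gamma_U),\,3/4\}$ for the multi-stack random-to-random shuffle;
\item $\max\{1/(2\gamma_U),\,3/(4q_U)\}$ for its restricted version;
\item $\max\{1/(2\gamma_U),\,1/q_U\}$ for the ordered labeled model;
\item $\max\{1/(2\gamma_U),\,1/(2q_U)\}$ for the ordered balanced model.
\end{enumerate}
\end{theorem}

Together with Remark~\ref{rem:prod}, this proves Conjectures 1.11--1.14 of~\cite{GHS}. Parts (a) and (b) were known when $\gamma_U\le1/2$ and $\gamma_U\le q_U/2$, respectively~\cite[Theorem~1.7]{GHS}.

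\begin{remark}\label{rem:prod}
Conjectures 1.11 and 1.12 also state that $dn$ independent balls have cutoff at the time in (c). This part is elementary. At time $nt$, a ball started in urn $i$ has an atom of mass $e^{-(1-U(i,i))t}$ at its starting position, and the rest of its law is uniform within each urn. Its worst-case squared Hellinger distance from equilibrium is thus at most $e^{-t\min\{q_U,2\gamma_U\}+o(t)}$, with equality as long as this is much larger than $1/n$. The claim follows because the Hellinger affinity is multiplicative.
\end{remark}

\subsection{Examples}

\begin{example}[Weighted random-to-random]
Take $d=r=1$, so that a card is moved from $x$ to $y$ with a balanced density $P(x,y)$. Then $T=\max\{1/(2\gamma),3/(4q)\}$. If $P(x,y)=a(x)a(y)$ with $\int a=1$, then $\gamma=q$ and $T=3/(4\min a)$. If $P(x,y)=p(y-x \bmod 1)$ for a probability density $p$, then
\[
T=\max\Big\{\frac34,\ \sup_{j\ne0}\frac1{2(1-\re\hat p(j))}\Big\}.
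\]
\end{example}

\begin{example}[Transpositions with rare insertions]
At rate $1-\alpha$ perform a random transposition, and at rate $\alpha$ a random-to-random move. Then $\gamma=q=2-\alpha$. So $T=1/2$ for $\alpha=0$, whereas $T=3/(8-4\alpha)$ for $\alpha>0$. An arbitrarily small fixed proportion of insertions lowers the constant from $1/2$ to nearly $3/8$.
\end{example}

\begin{example}[A non-normal rule]
Following~\cite{GP}, index the stacks by binary words of length $k$. Let $\mu$ be uniform on the cyclic shift and the cyclic shift that flips the bit it wraps around. All nontrivial eigenvalues of $U$ vanish, so the multi-stack shuffle has $T=3/4$ for every $k$. In contrast, the gap of $(U+U^{\mathsf T})/2$ tends to zero as $k$ grows.
\end{example}

\subsection{Related work}

The random-to-random shuffle was introduced by Diaconis and Saloff-Coste~\cite{DSC}. The coupling bound of Morris and Qin~\cite{MQ} does not reach the constant $3/4$. The sharp bound in~\cite{BN} uses the eigenvalues found by Dieker and Saliola~\cite{DiS}, and it also gives a window of order $n$. Our proof does not use these eigenvalues, and it identifies only the leading order. We know of no earlier cutoff theorem for insertion shuffles with a general kernel.

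For exchanges, cutoff is known for random $k$-cycles~\cite{BSZ}, for more general conjugacy classes~\cite{BS}, and for transpositions with two-valued weights~\cite{BBP,NY}. For the unordered urn model of~\cite{GHS}, Goenka and Prodromidis~\cite{GP} determined the mixing time up to the order of the window, and the limit profile under spectral conditions.

Oliveira~\cite{Oli} asked which particle systems have mixing times governed by one particle. Hermon, Kozma and Salez~\cite{HKS} recently proved a sharp result of this kind for symmetric exclusion on a large class of graphs. Their proof compares Dirichlet forms and uses reversibility. The general criterion of Pedrotti and Salez~\cite{PS} does not need reversibility, but it does not locate the cutoff.

\subsection{Proof strategy}

We decompose the law of the deck according to the \emph{level} $k=N-\lambda_1$ of the irreducible representations $\lambda$. Treating low and high levels separately goes back to~\cite{DS}, and is also central to~\cite{HKS}. A direct $\ell^2$ bound fails in our generality, because of the event that no move occurs. We therefore first show that the deck has almost full entropy after a short time. After a truncation, this disposes of all levels above $\delta n$. Entropy and levels were combined in a related way by Jiang~\cite{Jia}.

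Level $k\le\delta n$ is described by $k$ tagged cards. Nonreversibility is handled by a Lyapunov norm for one card, and we use its $k$th tensor power. This norm has a condition number exponential in $k$, while each insertion shifts a macroscopic number of cards. The main difficulty is to show that these two features are compatible. We do so in Proposition~\ref{pro:key}, by factoring each move through the state in which the picked cards are held in the hand. The result bounds the generator by that of $k$ independent cards, with a small multiple of the random-to-random Dirichlet form to spare.

The spare term produces the constant $3/4$. If the deck is encoded by independent uniform keys, this form dominates the one for resampling keys. A trace inequality then shows that each tagged card has only about $\sqrt n$ slow modes, rather than $n$. Wang~\cite{Wan} used keys to prove entropy contraction for the random-to-random shuffle, and the entropy inequality for orders in Lemma~\ref{lem:ent} is the antichain case of that result.

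The lower bounds use Wilson's method~\cite{Wil} and a smoothed form of Subag's statistic~\cite{Sub}.

\subsection{Open problems}

When \eqref{eq:bal} fails, the cards that are not picked are transported by a deterministic flow, which concentrates them near its stable fixed points.

\begin{question}
Determine the cutoff time of a mean-field shuffle with unbalanced insertions.
\end{question}

\begin{question}
Is the window in Theorem~\ref{thm:main} always $O(n)$?
\end{question}

\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes the setting, and Section~\ref{sec:single} studies the single card chain. Section~\ref{sec:high} contains the estimates for high levels. Sections~\ref{sec:key} and~\ref{sec:trace} treat the low levels. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:end} concludes.

\subsection{Notation}

Constants $c,C>0$ may change from line to line. They depend on the shuffle and on parameters fixed earlier, but never on $n$ or $k$. We take $n$ large. For an operator $B$, we write $\re B=(B+B^*)/2$. \emph{From now on, time is sped up by a factor $n$}, so the claimed cutoff time is $T\log n$.

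\section{Preliminaries}\label{sec:prelim}

Fix a move type, and call $x$ \emph{admissible} if the positions $z_m(x)$ are distinct. Removing these positions and closing the gaps gives a set $V^\circ$ that does not depend on $x$. Let $\widehat V=V^\circ\sqcup[r]$, and call $[r]$ the \emph{hand}. Let $\iota_x\colon\widehat V\to V$ be the bijection that sends slot $m$ to $z_m(x)$ and preserves stacks and order on $V^\circ$. Every move has the form
\[
g_{x,y}=\iota_y\,\sigma\,\iota_x^{-1},
\]
where $\sigma$ fixes $V^\circ$. In a unitary representation of $S_N$, the generator and its Dirichlet form are
\[
\cL=n\sum_{\text{types}}\int(g_{x,y}-1)P(\dd x,\dd y),\qquad
\cE(h)=-\re\ip{h,\cL h}=\frac n2\sum_{\text{types}}\int\|g_{x,y}h-h\|^2P(\dd x,\dd y).
\]
For an interval $\beta$ of a stack, let $c_{p,p'}$ move the card at $p$ to $p'$ by insertion. Define the symmetric operator $\cR_\beta$ by its quadratic form
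\[
\cR_\beta(h)=\frac1{2|\beta|}\sum_{p,p'\in\beta}\|c_{p,p'}h-h\|^2 .
\]
Let $\cR$ be the sum of the $\cR_\beta$ as $\beta$ ranges over the whole insertion stacks.

We regard $\ell^2(V^k)$ as a space of real functions of $k$ \emph{particles}, on which $g$ acts by $h\mapsto h\circ g$. A function is \emph{off-diagonal} if it vanishes whenever two particles coincide. Let $\cV_k$ be the space of off-diagonal functions that sum to zero in each coordinate.

We use the following standard facts; see~\cite{Dia,Ing}. Let $V_\lambda$ be the irreducible representation indexed by $\lambda$, of dimension $d_\lambda$. If $\lambda_1=N-k$ and $\bar\lambda=(\lambda_2,\lambda_3,\dots)$, then $d_\lambda\le\binom Nkd_{\bar\lambda}$. By Young's rule, $V_\lambda$ occurs $d_{\bar\lambda}$ times in the off-diagonal functions of $k$ particles, and does not occur for $k-1$ particles. These copies therefore lie in $\cV_k$, and
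\begin{equation}\label{eq:young}
\sum_{\lambda_1=N-k}d_\lambda\|e^{t\cL}\|_{\HS(V_\lambda)}^2\le\binom Nk\|e^{t\cL}\|^2_{\HS(\cV_k)}.
\end{equation}
The sum of all transpositions acts on $V_\lambda$ as the sum of the contents of $\lambda$. The sum of all $3$-cycles acts as the sum of the squared contents, minus $\binom N2$.

We also use two trace inequalities. For a square matrix $B$, a bounded self-adjoint operator $A$, and an orthogonal projection $\mathsf P$ onto a finite-dimensional space $F$,
\begin{equation}\label{eq:tr}
\|e^B\|_{\HS}^2\le\Tr e^{2\re B},\qquad \Tr_Fe^{-\mathsf PA\mathsf P}\le\Tr(\mathsf Pe^{-A}\mathsf P).
\end{equation}
The first is~\cite[Theorem~IX.3.1]{Bha}. The second is Jensen's inequality in an eigenbasis of $\mathsf PA\mathsf P$. By the min--max principle, $\Tr e^{-A}$ does not increase when the matrix $A$ is increased or compressed to a subspace.

\section{Properties of the single card chain}\label{sec:single}

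\begin{lemma}\label{lem:gap}
We have $0<\gamma\le q$. If $\gamma<q$, then $L$ has an eigenvalue of real part $-\gamma$ whose eigenfunction is Lipschitz on each stack.
\end{lemma}

\begin{proof}
Since $J$ is compact, the essential spectrum of $L$ is the range of $-a$, and the rest of the spectrum consists of isolated eigenvalues. By irreducibility, $\re\ip{f,Lf}=-\frac12\iint J(\omega,\omega')|f(\omega)-f(\omega')|^2$ is negative unless $f$ is constant. This proves the first claim. If $Lf=\lambda f$ with $\re\lambda>-q$, then $f=Jf/(a+\lambda)$ is Lipschitz.
\end{proof}

Identify $\ell^2(V)$ with the step functions on $\Omega$, and let $L_n$ be the compression of $L$ to this subspace. Let $\Pi$ be the projection onto constants. Call $e\colon V\to\mathbb R$ \emph{regular} if $|e|\le C$ and $|e(i,p+1)-e(i,p)|\le C/n$.

Given $R$, cut each stack into $R$ intervals of nearly equal length, called \emph{cells}. Let $Q$ be the operator that averages over cells, and put
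\[
\Lambda=\gamma Q+\sum_iq_i\mathbf 1_{\text{stack }i}(I-Q).
\]

\begin{lemma}\label{lem:W}
For every $\varepsilon>0$ there are a constant $R$ and positive definite symmetric operators $W=W_n$ on $\ell^2(V)$ with the following properties. Each of $W-I$ and $W^{-1}-I$ is a sum of at most $C$ kernels $n^{-1}e(z)e'(z')$ with $e,e'$ regular, and
\[
\re\big(W(L_n-q\Pi)W^{-1}\big)\le-\Lambda+2\varepsilon.
\]
\end{lemma}

\begin{proof}
On $L^2(\Omega)$, the operator $K=L-q\Pi+\gamma-\varepsilon$ has its spectrum in the open left half-plane. It is a compact perturbation of $-b$, where $b=a-\gamma+\varepsilon\ge\varepsilon$. Hence
\[
M=\int_0^\infty e^{sK^*}\,2b\,e^{sK}\,\dd s
\]
is positive and invertible, and solves the Lyapunov equation $K^*M+MK=-2b$. By Duhamel's formula, $e^{sK}-e^{-sb}$ is compact, so $M-I$ is compact. Moreover,
\[
\re(M^{1/2}KM^{-1/2})=-M^{-1/2}bM^{-1/2}\le-c.
\]
This strict inequality survives when $M^{1/2}-I$ is replaced by a close symmetric approximation $B$ of finite rank with a smooth kernel. Let $W-I$ be the compression of $B$ to step functions. Then $W^{\pm1}$ has the stated form. The compressions of $B$ and $J$ and the step approximations of $a$ converge in norm. Therefore
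\[
S:=-\re\big(W(L_n-q\Pi)W^{-1}\big)\ge\gamma-\varepsilon
\]
for large $n$. Finally, $S$ is multiplication by the step approximation of $a$, plus $n^{-1}$ times a kernel that is regular in each variable. It follows that $\|(I-Q)SQ\|\le C/R$, and that $(I-Q)S(I-Q)\ge(I-Q)\Lambda-C/R$. Take $R$ large.
\end{proof}

\section{Comparison of Dirichlet forms and growth of entropy}\label{sec:high}

The first lemma is a comparison argument in the style of~\cite{DSC}. We write $\lambda'$ for the conjugate partition.

\begin{lemma}\label{lem:high}
Fix $\delta>0$. Suppose that $\lambda_1<N-\delta n$, and if $G=A_N$, also that $\lambda_1'<N-\delta n$. Then $\cE(h)\ge c_\delta n\|h\|^2$ on $V_\lambda$.
\end{lemma}

\begin{proof}
Call a random permutation $g$ \emph{cheap} if $n\E\|gh-h\|^2\le C\cE(h)$ in every unitary representation. Products of boundedly many cheap permutations and their inverses are cheap, whatever their joint law. Since each $P$ is bounded below, a uniformly chosen move of any type is cheap.

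For an insertion type, $\iota_{y'}\iota_y^{-1}=g_{x,y'}g_{x,y}^{-1}$ is thus cheap whenever $y$ and $y'$ are each uniform. It follows that the exchange $g_{x,x}=(\iota_x\iota_y^{-1})g_{x,y}$ is cheap. Letting $y,y'$ differ in one coordinate shows that a uniform $c_{p,p'}$ in an insertion stack is cheap. So is a uniform transposition in that stack, which is a product of two such moves.

Fix a set $F$ with $r_{\max}+2$ positions in each stack, where $r_{\max}$ is the largest number of slots. Let $G_F$ be generated by the exchanges $g_{x,x}$ of all types with all $z_m(x)$ in $F$, and by the transpositions of $F$ within insertion stacks. The conjugate of each generator by a uniform element of $S_n^d$ is cheap. Since $|F|$ is bounded, the same holds for every element of $G_F$.

Suppose that $\sigma(m)\ne m$ and that $x,x'$ differ only in the position of slot $m$. Then $g_{x',x'}g_{x,x}^{-1}$ is a $3$-cycle on $z_m(x),z_m(x'),z_{\sigma(m)}(x)$. By irreducibility, the supports of the $3$-cycles in $G_F$ form a connected hypergraph on $F$. So $G_F$ contains the alternating group of $F$, and it is the symmetric group of $F$ if $G=S_N$. Hence a uniform $3$-cycle of $V$ is cheap, and if $G=S_N$, so is a uniform transposition. In particular, the moves generate $G$.

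The sum of the contents of $\lambda$ is at most $N(\lambda_1-1)/2$. Summing over diagonal hooks shows that the sum of their squares is at most $N\max\{\lambda_1,\lambda_1'\}^2/3$. Thus the relevant character ratio is at most $1-c_\delta$.
\end{proof}

Let $X_t$ be the deck at time $t$, viewed as a map from positions to cards, and let $H$ denote Shannon entropy. Revealing positions one at a time, as we do below, is an idea from Morris's entropy method~\cite{Mor}.

\begin{lemma}\label{lem:ent}
For all $t\ge0$, we have $H(X_t)\ge(1-e^{-ct})(N\log n-Cn)$.
\end{lemma}

\begin{proof}
For a random deck $X$ and a type $\tau$, let $X'$ result from an independent uniform admissible move of type $\tau$. Put $\ell_\tau=H(X')-H(X)\ge0$. We claim that
\begin{equation}\label{eq:def}
H(X)\ge N\log n-Cn-Cn\sum_\tau\ell_\tau.
\end{equation}
The generator contains these uniform moves at rate $cn$, and the remaining moves do not decrease entropy. By concavity, $\frac{\dd}{\dd t}H(X_t)\ge cn\sum_\tau\ell_\tau$, so \eqref{eq:def} implies the lemma.

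Let $Y$ be the restriction of $X$ to the non-insertion stacks, and let $A$ record the stack of each card. Then $H(X)\ge H(Y)+H(X\mid Y,A)$. We bound the two terms separately.

\emph{Insertion stacks.} Fix $(Y,A)$. Encode uniform orders of the insertion stacks by independent uniform keys, one for each card. Let $f$ be the density of the actual orders. Tensorisation of entropy gives
\[
\Ent f\le\sum_c\E\Ent(f\mid\text{keys of the cards other than }c)\le\sum_c\E\Ent(f\mid\text{orders of the cards other than }c).
\]
Write $X\setminus c$ for the deck with $c$ deleted. After averaging over $(Y,A)$, the cards of stack $i$ contribute
\[
n\big(\log n-H(\text{position of }c\mid c,X\setminus c)\big)
\]
to the right-hand side, where $c$ is now a uniform card of stack $i$. The bracket is the relative entropy lost in passing from $X$ to $(c,X\setminus c)$. An insertion type $\tau$ with a slot in stack $i$ factors through this map, so the bracket is at most $\ell_\tau$. Hence $H(X\mid Y,A)\ge\sum_i(\log n!-n\sum_\tau\ell_\tau)$, where $i$ ranges over the insertion stacks.

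\emph{Other stacks.} Reveal $Y$ in rounds. In each round, reveal one uniform new position from each of these stacks in turn. Consider a step in stack $j$ at which every stack has at least $u>2r_{\max}$ unrevealed positions. Choose an exchange type $\tau$ with a slot $m$ in stack $j$, and let $m'=\sigma(m)$.

Sample uniform admissible positions $z=(z_1,\dots,z_r)$. Then sample a uniform set $Z$ that avoids them and has as many positions in each stack as have been revealed. By symmetry, $(Z,z_m)$ has the law of the revealed set and the next position. The move at $z$ gives a deck $X'$ that agrees with $X$ on $Z$ and satisfies $X'(z_{m'})=X(z_m)$. With $z^-=(z_l)_{l\ne m'}$, we get
\[
H\big(X(z_m)\mid X|_Z,Z,z_m\big)\ge H(z_{m'}\mid X',z^-,Z)\ge H(z_{m'}\mid z^-,Z)-I(z,Z;X')\ge\log(u-r)-\ell_\tau.
\]
The last step uses $I(z,Z;X')=I(z;X')=\ell_\tau$. By the chain rule, each of these stacks contributes at least $n\log n-Cn-n\sum_\tau\ell_\tau$ to $H(Y)$. This proves \eqref{eq:def}.
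\end{proof}

\section{Reduction to independent cards}\label{sec:key}

For a one-particle operator $B$, let $\Gamma(B)$ apply $B$ to every particle. Let $\dd\Gamma(B)$ be the sum over particles of $B$ applied to that particle. For $h\in\ell^2(V^k)$ and $z\in V$, let $\partial_zh$ be the $k$-tuple of functions of $k-1$ particles obtained by freezing one particle at $z$. Operators act on such tuples componentwise. Then
\begin{equation}\label{eq:partial}
\sum_z\|\partial_zh\|^2=k\|h\|^2,\qquad \ip{h,\dd\Gamma(B)h}=\sum_{z,z'}B(z,z')\ip{\partial_zh,\partial_{z'}h}.
\end{equation}
Throughout this section, $W$ is as in Lemma~\ref{lem:W}, and $\rho=\sqrt{k/n}$ is at most a small constant.

\begin{proposition}\label{pro:key}
There are $c,C>0$ such that the following holds for $1\le k\le cn$ and $0\le\eta\le c$. If $f\in\ell^2(V^k)$ is off-diagonal and $h=\Gamma(W)f$ has norm one, then
\[
\ip{h,\Gamma(W)\cL f}\le\ip{h,\dd\Gamma(WL_nW^{-1})h}-\eta\cR(h)+C\eta k+C\sqrt\rho\,\big(k+\cR(h)\big).
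\]
\end{proposition}

\subsection{Sectors of the hand}

Fix a move type. Let $\sC_xh=h\circ\iota_x$, a unitary map from $\ell^2(V^k)$ to $\ell^2(\widehat V^k)$. \emph{Sector $j$} consists of the functions supported on configurations with exactly $j$ particles in the hand. We write $w^{(j)}$ for the part of $w$ in sector $j$, and put $\sS_xh=(\sC_xh)^{(0)}$.

Call an operator $B$ on $\ell^2(V^\circ)\oplus\ell^2([r])$ \emph{nearly trivial} if the diagonal blocks of $B-I$ have norm $O(1/n)$ and its other two blocks have norm $O(n^{-1/2})$.

\begin{lemma}\label{lem:sector}
Let $B$ be nearly trivial and $j\le r$. The block of $\Gamma(B)-I$ from sector $j$ to sector $j'$ has norm at most $(C\rho)^{|j-j'|}$ if $j'\ne j$, and at most $C\rho^2$ if $j'=j$.
\end{lemma}

\begin{proof}
Split each sector according to the set $S$ of particles in the hand. The block of $\Gamma(B)$ from $S$ to $S'$ has norm at most $(1+C/n)^k(C/\sqrt n)^{|S\triangle S'|}$. For $S=S'$, it is within $C\rho^2$ of the identity.

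Consider the pairs with $|S\setminus S'|=u$ and $|S'\setminus S|=v$. Each $S$ belongs to at most $2^rk^v$ of them, and each $S'$ to at most $2^{r+v}k^u$. By Schur's test, these blocks together have norm at most $C(C\rho)^{u+v}$. Now sum over $u\le r$, with $v=u+j'-j$ and $(u,v)\ne(0,0)$.
\end{proof}

Let $W_x=\sC_xW\sC_x^{-1}$ on $\ell^2(\widehat V)$, and fix an admissible $x^0$. Let $\widehat W$ be the $V^\circ$ block of $W_{x^0}$, extended by the identity on the hand. It is symmetric and commutes with $\sigma$. On $V^\circ$, the maps $\iota_x$ and $\iota_{x^0}$ differ by at most $r$ positions. By the form of $W$, the operator $B_x=W_x\widehat W^{-1}$ is therefore nearly trivial, and so is $B_x^*B_x$.

For off-diagonal $f$ and $h=\Gamma(W)f$, set
\[
u_x=\sC_xh,\qquad w_x=\Gamma(\widehat W)\sC_xf,\qquad w_x^+=\Gamma(\widehat W)^{-1}\sC_x\Gamma(W)h.
\]
Below, $L^2(\dd x)$ refers to admissible $x$.

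\begin{lemma}\label{lem:hand}
The following hold for functions of at most $k$ particles.
\begin{enumerate}[label=(\alph*)]
\item For each $x$, we have $\|w_x-u_x\|+\|w_x^+-u_x\|\le C\rho\|h\|$.
\item The parts of $w_x-u_x$ and $w_x^+-u_x$ in sector $0$, and the parts of $w_x$ and $w_x^+$ in sectors $2$ and above, have $L^2(\dd x)$ norm at most $C\rho^2\|h\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f$ is off-diagonal, $w_x$ has at most one particle in each slot, so it lies in sectors $0,\dots,r$. We have $u_x=\Gamma(B_x)w_x$ and $w_x^+=\Gamma(B_x^*B_x)w_x$. By Lemma~\ref{lem:sector}, both are within $C\rho\|w_x\|$ of $w_x$. Hence $\|w_x\|\le2\|h\|$, and (a) follows.

Consider the part of $w_x$ in which exactly the slots $m_1,\dots,m_j$ are occupied. It can be identified with the sector $0$ part of $\Gamma(\widehat W)\sC_x\tilde f$, where $\tilde f=\partial_{z_{m_1}(x)}\cdots\partial_{z_{m_j}(x)}f$. As $\tilde f$ is off-diagonal, this part has norm at most $2\|\Gamma(W)\tilde f\|$. The sum of $\|\Gamma(W)\tilde f\|^2$ over the $j$ positions is at most $(k\|W^{-1}\|^2)^j\|h\|^2$. So $w_x^{(j)}$ has $L^2(\dd x)$ norm at most $C\rho^j\|h\|$. Part (b) now follows from Lemma~\ref{lem:sector}.
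\end{proof}

\subsection{Decoupling the shifts}

The operator $\sS_x$ shifts the particles that lie below the removed positions. The next lemma shows that, on average, this shift may be taken independent of the position of the particle in the hand. Put
\[
A^\pm_z=\sum_{z'}W^{\pm1}(z,z')\,\partial_{z'}h.
\]
If $\|h\|=1$, then \eqref{eq:partial} shows that $A^\pm_{z_m(x)}$ has $L^2(\dd x)$ norm $O(\rho)$.

\begin{lemma}\label{lem:dec}
Fix an insertion type, a slot $m$, and a function $\varphi$ with $|\varphi|\le1$. If $\|h\|=1$ and $\xi$ is uniform on $[0,1]^r$, then
\[
\E_\xi\Big\|\int\varphi(x)(\sS_x-\sS_\xi)A^\pm_{z_m(x)}\,\dd x\Big\|^2\le\frac{C\rho}n\big(k+\cR(h)\big).
\]
\end{lemma}

\begin{proof}
The operator $\sS_x$ is a product of $r$ commuting contractions, each of which deletes one position from its own stack. Write $\sS_p$ for the deletion of position $p$ from a given insertion stack. For independent uniform $p,p'$, the definition of $\cR$ gives
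\begin{equation}\label{eq:SR}
\E\|(\sS_p-\sS_{p'})h\|^2\le2\cR(h)/n.
\end{equation}
By Lemma~\ref{lem:W}, $A_z^\pm$ is the sum of $\partial_zh$ and boundedly many terms $e(z)bh$, where $b=n^{-1}\sum_{z'}e'(z')\partial_{z'}$.

We treat these terms first. We have
\[
\sS_xbh=\frac1n\sum_{v\in V^\circ}e'(\iota_xv)\,\partial_v\sS_xh+\frac1n\sum_{l=1}^re'(z_l(x))\,\sS_x\partial_{z_l(x)}h.
\]
Put $b^\circ=n^{-1}\sum_ve'(\iota_{x^0}v)\partial_v$. By \eqref{eq:partial} and regularity, $\|b^\circ\|\le C\rho$ and $\|\sS_xbh-b^\circ\sS_xh\|\le C\sqrt k/n$. With \eqref{eq:SR}, this gives $\E\|(\sS_x-\sS_\xi)bh\|^2\le C\rho^2(\cR(h)+1)/n$, which suffices.

It remains to treat $\partial_{(i,p)}h$, where $i=i_m$ and $p=\lceil nx_m\rceil$. Let $\ell=\lceil1/\rho\rceil$. Let $\chi_p$ be the indicator that no particle lies in positions $[p-\ell,p+\ell]$ of stack $i$ of $V^\circ$. Split the integrand using $1=\chi_p+(1-\chi_p)$. For each configuration, $\chi_p$ vanishes for at most $(2\ell+1)k$ values of $p$. Applying Cauchy--Schwarz in $x$, configuration by configuration, bounds the contribution of $1-\chi_p$ by $C(\ell k/n)(k/n)\le C\rho k/n$.

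For the contribution of $\chi_p$, we use Jensen's inequality and change $x$ to $\xi$ one coordinate at a time. Deletions in other stacks commute with $\partial_{(i,p)}$. By \eqref{eq:partial} and \eqref{eq:SR}, they contribute at most $C\rho^2\cR(h)/n$. For stack $i$, we claim that for every $p'$,
\begin{equation}\label{eq:near}
\sum_p\|\chi_p(\sS_p-\sS_{p'})\partial_{(i,p)}h\|^2\le\frac1\ell\sum_{p''}\|(\sS_{p''}-\sS_{p'})h\|^2.
\end{equation}
Averaging over $p'$ and using \eqref{eq:SR} then gives a contribution of at most $2\rho\cR(h)/n$, which completes the proof.

To prove \eqref{eq:near}, fix the frozen particle, and a configuration $\mathbf v$ of the others with $\chi_p(\mathbf v)=1$. Deleting any position within distance $\ell$ of $p$ has the same effect on $\mathbf v$ as deleting $p$. So the value of $(\sS_p-\sS_{p'})\partial_{(i,p)}h$ at $\mathbf v$ is zero if $|p'-p|\le\ell$. Otherwise, it equals the value of $(\sS_{p''}-\sS_{p'})h$ at
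\[
\begin{cases}(p,\mathbf v)&\text{for each }p''\in[p+1,p+\ell],\ \text{ if }p'>p+\ell,\\ (p-1,\mathbf v)&\text{for each }p''\in[p-\ell,p-1],\ \text{ if }p'<p-\ell.\end{cases}
\]
Average over these $\ell$ choices of $p''$. The sign of $p'-p''$ tells us which case occurred. The frozen particle is the only one in $[p''-\ell,p''-1]$ in the first case, and the only one in $[p'',p''+\ell-1]$ in the second. Hence each pair consisting of $p''$ and a $k$-particle configuration is used at most once. This proves \eqref{eq:near}.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:key}}

Since $\widehat W$ is symmetric and commutes with $\sigma$, each move type contributes
\begin{equation}\label{eq:form}
n\int\ip{w_x^+,\,w_y\circ\sigma-w_x}P(\dd x,\dd y)
\end{equation}
to $\ip{h,\Gamma(W)\cL f}$. We split this by sector, recalling that $n\rho^2=k$. By Lemma~\ref{lem:hand}(b), sectors $2$ and above contribute $O(k\rho^2)$.

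\emph{Sector $0$.} Here $\sigma$ acts trivially, so an exchange contributes nothing. For an insertion type, consider the bilinear form
\[
\mathcal B(v,v')=n\iint\ip{v_x,v'_y-v'_x}P(x,y)\,\dd x\,\dd y.
\]
By \eqref{eq:bal}, it is unchanged when a constant vector is added to $v$ or to $v'$. Write $\Var(v)$ for the variance of $v_x$ under uniform $x$. Then
\[
|\mathcal B(v,v')|\le Cn\sqrt{\Var(v)\Var(v')},\qquad \mathcal B(v,v)=-\frac n2\iint\|v_x-v_y\|^2P\le-cn\Var(v).
\]
By Lemma~\ref{lem:hand}(b), sector $0$ thus contributes at most $-cn\Var(u^{(0)})+Ck\rho^2$.

By \eqref{eq:partial}, $\int\|u_x-u_x^{(0)}\|^2\dd x\le rk/n$, so $n\Var(u^{(0)})\ge n\Var(u)-rk$. Varying one coordinate of $x$ shows that $n\Var(u)\ge\cR_\beta(h)$ for each stack $\beta$ used by this type. Summing over types, we see that for all small $\eta\ge0$, sector $0$ contributes at most
\[
-\eta\cR(h)+C\eta k+Ck\rho^2.
\]

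\emph{Sector $1$.} We have $\partial_zf=\Gamma(W)^{-1}A_z^-$ and $\partial_z\Gamma(W)h=\Gamma(W)A_z^+$. Both $\Gamma(W)^{-1}A_z^\pm$ are linear combinations of the $\partial_{z'}f$, so they are off-diagonal and Lemma~\ref{lem:hand}(a) applies to them. Therefore the parts of $w_x$ and $w_x^+$ in which only slot $m$ is occupied, by a single particle, are $\sS_xA^-_{z_m(x)}$ and $\sS_xA^+_{z_m(x)}$, up to errors of $L^2(\dd x)$ norm $O(\rho^2)$. Up to $O(k\rho)$, sector $1$ contributes
\begin{equation}\label{eq:one}
n\sum_m\int\ip{\sS_xA^+_{z_m(x)},\ \sS_yA^-_{z_{\sigma(m)}(y)}-\sS_xA^-_{z_m(x)}}P(\dd x,\dd y).
\end{equation}
We now remove the operators $\sS$.

First consider terms with $\sS_x$ on both sides. These are all the terms for an exchange, and the subtracted terms for an insertion. For $z=z_m(x)$, the norm of $(I-\sS_x^*\sS_x)A_z^-$ is that of the part of $\sC_xA_z^-$ outside sector $0$. By Lemma~\ref{lem:hand}(a), this part is within $C\rho\|A_z^-\|$ of the corresponding part of $\Gamma(\widehat W)\sC_x\partial_zf$. The latter is a component of $w_x$ in sectors $2$ and above. So $(I-\sS_x^*\sS_x)A^-_{z_m(x)}$ has $L^2(\dd x)$ norm $O(\rho^2)$, and removing $\sS_x$ costs $O(k\rho)$. For an exchange, we may then extend the integral to inadmissible $x$ at a cost of $O(\rho^2)$, since these have measure $O(1/n)$ given any one coordinate.

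For the remaining terms of an insertion type, we replace $\sS_x$ and then $\sS_y$ by $\sS_\xi$, and average over $\xi$. Lemma~\ref{lem:dec}, with $\varphi$ proportional to $P(\cdot,y)$ or $P(x,\cdot)$, bounds the cost by
\[
Cn\rho\sqrt{\rho(k+\cR(h))/n}\le C\sqrt\rho\,(k+\cR(h)).
\]
The operator $\E_\xi(I-\sS_\xi^*\sS_\xi)$ is multiplication by a function bounded by $r\rho^2$. So removing $\sS_\xi$ costs $O(k\rho^2)$.

With the operators $\sS$ removed, the sum of \eqref{eq:one} over all types is $\sum_{z,z'}L_n(z,z')\langle A_z^+,A_{z'}^-\rangle$. By \eqref{eq:partial}, this equals $\ip{h,\dd\Gamma(WL_nW^{-1})h}$. \qed

\section{Trace estimates}\label{sec:trace}

The following lemma is the source of the constant $3/4$.

\begin{lemma}\label{lem:trace}
Let $\beta$ be an interval of $b$ positions, $1\le j\le b/2$, and $s\ge8$. The trace of $e^{-s\cR_\beta}$ on $\ell^2(\beta^j)$ is at most $(C\sqrt{bj})^j$, where $C$ is an absolute constant.
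\end{lemma}

\begin{proof}
We first consider off-diagonal functions. Regard them as functions of the ranks of cards $1,\dots,j$ in a deck of $b$ cards, ordered by independent uniform keys. With the inner product given by expectation,
\[
\cR_\beta(h)=\sum_c\E\Var(h\mid\text{order of the cards other than }c)\ge\sum_c\E\Var(h\mid\text{keys other than that of }c).
\]
The right-hand side is the Dirichlet form of the process that resamples each key at rate one. By the second inequality in \eqref{eq:tr}, the trace is at most $b^j$ times the probability that, in this process, cards $1,\dots,j$ have the same ranks at times $0$ and $s$.

Let $u$ be the number of other cards whose keys have been resampled, and condition on everything except their final keys. The final keys of cards $1,\dots,j$ cut $[0,1]$ into intervals of lengths $\Delta_0,\dots,\Delta_j$. Our event prescribes how many of the $u$ keys fall in each interval. A multinomial vector is a Poisson vector conditioned on its sum, so this has probability at most
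\[
e\sqrt u\prod_{l=0}^j(u\Delta_l)^{-1/2}.
\]
The vector $\Delta$ is uniform on the simplex and independent of $u$. The Dirichlet integral gives $\E\prod_l\Delta_l^{-1/2}\le(C\sqrt j)^j$. Also,
\[
\mathbb P(u<b/4)\le2^be^{-sb/4}\le e^{-b}\le(j/b)^{j/2}.
\]
The probability of our event is therefore at most $(C\sqrt{j/b})^j$, as required.

Finally, split $\ell^2(\beta^j)$ according to which particles coincide. There are at most $2^jj^{j-j'}$ patterns with $j'$ distinct positions. Each contributes at most $(C\sqrt{bj})^{j'}$, and $j\le\sqrt{bj}$.
\end{proof}

\begin{proposition}\label{pro:low}
For every $\varepsilon_0>0$, there is $\delta\in(0,1/4)$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $1\le k\le\delta n$ and $t\ge0$, the operator norm of $e^{t\cL}$ on $\cV_k$ is at most $C^ke^{-(\gamma-\varepsilon_0)kt}$.
\item For $t=(T+\varepsilon_0)\log n$, we have $\sum_{1\le k\le\delta n}\binom Nk\|e^{t\cL}\|^2_{\HS(\cV_k)}\to0$.
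\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\varepsilon$ small in terms of $\varepsilon_0$, and take $W$ and $R$ from Lemma~\ref{lem:W}. With $C$ as in Proposition~\ref{pro:key}, choose a small $\eta>0$ with $C\eta\le\varepsilon$. Then choose a small $\delta<1/(8R)$ with $C\delta^{1/4}\le\min\{\varepsilon,\eta/2\}$.

The operator $\tilde\cL=\Gamma(W)\cL\Gamma(W)^{-1}$ acts on $\Gamma(W)\cV_k$. On this space, $\dd\Gamma(W\Pi W^{-1})$ vanishes, because $\dd\Gamma(\Pi)$ vanishes on $\cV_k$. Also, $\cR\ge(2R)^{-1}\sum_\beta\cR_\beta$, where the sum is over the cells of the insertion stacks. By Proposition~\ref{pro:key} and Lemma~\ref{lem:W}, every $h\in\Gamma(W)\cV_k$ satisfies
\[
\langle h,\tilde\cL h\rangle\le-\ip{h,\mathcal Hh},\qquad\text{where}\quad\mathcal H=\dd\Gamma(\Lambda)-4\varepsilon k+\frac\eta{4R}\sum_\beta\cR_\beta.
\]
Conjugation by $\Gamma(W)$ changes operator and Hilbert--Schmidt norms by a factor of at most $C^k$. Since $\Lambda\ge\gamma$, part (a) follows. By \eqref{eq:tr} and the min--max principle, we also have
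\[
\|e^{t\cL}\|^2_{\HS(\cV_k)}\le C^k\Tr_{\ell^2(V^k)}e^{-2t\mathcal H}.
\]

Decompose $\ell^2(V)$ into the range of $Q$, of dimension $dR$, and the spaces of mean-zero functions on the individual cells. The operator $\Lambda$ is scalar on each summand. Permutations of a cell $\beta$ act trivially on all summands but its own. So the trace factorises once each particle is assigned to a summand.

Suppose that $j$ particles are assigned to a cell of stack $i$. They contribute at most $(ne^{-2q_it})^j$ in any case. If $i$ is an insertion stack, they contribute at most $(C\sqrt{nj}\,e^{-2q_it})^j$, by Lemma~\ref{lem:trace}. We multiply by $\binom Nk\le N^k/k!$, sum over $k$, and use $j^{j/2}\le e^{j/2}\sqrt{j!}$. The sum in (b) is then at most
\[
\exp\big(Cne^{-2(\gamma-4\varepsilon)t}\big)\prod_{i=1}^d\Big(\sum_{j\ge0}\frac{\big(Cn^{2\theta_i}e^{-2(q_i-4\varepsilon)t}\big)^j}{\sqrt{j!}}\Big)^R-1.
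\]
By the definition of $T$, this tends to zero if $\varepsilon$ is small enough.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Identify each card $c$ with its initial position, and let $z_c(t)$ be its position at time $t$. The position of one card is a Markov chain. When the card is picked, it jumps with the rates of $L_n$, up to a total error $O(1/n)$ due to inadmissible exchanges. We write $a_n(z)$ for the rate at which $z$ is picked.

In addition, a card at $z$ is shifted by $\pm1$ at rates $r_\pm(z)=O(n)$. These rates change by $O(1)$ between neighbouring positions. By \eqref{eq:bal}, they satisfy $r_+-r_-=O(1)$.

\begin{lemma}\label{lem:wilson}
Let $Lf=\lambda f$, with $\re\lambda<0$ and $f$ Lipschitz on each stack, and write $f(i,p)$ for $f(i,p/n)$. Let $F_t=\sum_cb_cf(z_c(t))$, where $|b_c|\le1$. Then $\E|F_t-e^{\lambda t}F_0|^2\le Cn$ for all $t$. If $|F_0|\ge cn$ and $\varepsilon>0$ is small, then the total variation distance between the law of $F_t$ and its stationary law tends to one at $t=(1/(2|\re\lambda|)-\varepsilon)\log n$.
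\end{lemma}

\begin{proof}
Mollify $f$ at scale $n^{-1/2}$. This changes $F_t$ by $O(\sqrt n)$, and gives $|f'|\le C$ and $|f''|\le C\sqrt n$. By Taylor's formula, shifts contribute $O(n^{-1/2})$ to the drift of each card. Hence $F_t$ has drift $\lambda F_t+O(\sqrt n)$. Its jumps are $O(1)$ and occur at rate $O(n)$, so variation of constants gives the first claim. Letting $t\to\infty$ shows that $\E|F|^2\le Cn$ at stationarity. The second claim follows from Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{lem:surv}
For every stack $i$ and small $\varepsilon>0$, the total variation distance from stationarity tends to one at time $t=(\theta_i/q_i-\varepsilon)\log n$.
\end{lemma}

\begin{proof}
Choose $\alpha\in(0,1/8)$ and an interval inside $(0,1)$ on which $a(i,\cdot)\,t\le(\theta_i-3\alpha)\log n$. Let $B$ be the set of cards that start in the middle third of this interval, and put $D=n^{1/2+\alpha}$. The accumulated shift of a card is a martingale with bounded jumps at rate $O(n)$, plus a drift $O(1)$. So with probability $1-n^{-\omega(1)}$, it varies by at most $D/2$ on $[0,t]$ for every card.

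\emph{Cards that are never picked.} Consider the martingale
\[
Y_s=\sum_{c\in B}\mathbf 1\{c\text{ is not picked by time }s\}\exp\int_0^sa_n(z_c(u))\,\dd u,
\]
stopped when the bound on shifts first fails. Each term is at most $2n^{\theta_i-3\alpha}$, and each move kills boundedly many terms. Hence $\Var Y_t\le Cn^{1-3\alpha}\cdot nt=o(n^2)$, while $Y_0\asymp n$. With high probability, at least $cn^{1-\theta_i+3\alpha}$ cards of $B$ are therefore never picked.

If $\theta_i=1$, these cards are fixed points. A uniform element of $G$ has one fixed point on average, so we are done in this case.

\emph{A statistic for insertion stacks.} Let $\theta_i=3/4$. Fix a smooth $g$ supported in $[-1,1]$, with $g=1$ on $[-\frac12,\frac12]$ and $\int g=0$. Put
\[
\Psi=\sum_{c\in B}g\big((z_c-c)/D\big),
\]
where cards outside stack $i$ contribute zero. Since $\sum_{p\in\mathbb Z}g(p/D)=O(1)$, expanding the square gives $\E\Psi^2\le CD$ for a uniform deck. At time $t$, the cards that were never picked contribute at least $cn^{1/4+3\alpha}$ with high probability. It suffices to show that the other cards contribute a sum with second moment at most $D(\log n)^C$.

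For $j\ge0$ and $|\varphi|\le1$, define
\[
\Psi_{j,\varphi}(s)=\sum_{c\in B\text{ picked by time }s}\varphi(c)\,g^{(j)}\big((z_c(s)-c)/D\big),\qquad M_j=\sup_{s\le t,\ \varphi}\E\,\Psi_{j,\varphi}(s)^2,
\]
where the supremum is over deterministic $\varphi$. Call a card $c\in B$ \emph{near} if it has been picked, lies in stack $i$, and satisfies $|z_c-c|\le D+1$. While the bound on shifts holds, a near card last landed within $2D$ of $c$. Each card makes such a landing at rate $O(D/n)$.

By Poisson tail bounds, with probability $1-n^{-\omega(1)}$ there are at most $D\log^2n$ near cards at all times up to $t$. With the same probability, at most $n^{2\alpha}\log^2n$ of them have $c$ within $D+2$ of any given position. All quantities below are polynomially bounded, so the exceptional events are negligible in expectation.

The drift of $\Psi_{j,\varphi}$ has three parts.
\begin{itemize}[leftmargin=2em]
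\item \emph{Landings.} Since $J$ is Lipschitz and $\int g^{(j)}=0$, each card contributes $O(D^2/n^2)$. The total is $O(n^{2\alpha})$.
\item \emph{Picks.} A near card has $a_n(z_c)=a_n(c)+O(D/n)$. The total is $-\Psi_{j,a_n\varphi}+O(n^{2\alpha}\log^2n)$.
\item \emph{Shifts.} Put $\kappa(c)=(r_+(c)+r_-(c))/(2n)$, which is bounded. By Taylor's formula, the total is $n^{-2\alpha}\Psi_{j+2,\kappa\varphi}+O(\log^2n)$.
\end{itemize}

Next we bound the jumps. The picked cards contribute $O(1)$ if one of them is near before or after the move, and such moves have rate $O(D\log^2n)$. Otherwise they contribute nothing. A move that shifts an interval $I$ of stack $i$ contributes in addition
\[
\pm D^{-1}\Psi_{j+1,\varphi\mathbf 1_I}+O(D^{-1}n^{2\alpha}\log^2n).
\]
Here we replaced the condition $z_c\in I$ by $c\in I$, which affects only near cards with $c$ within $D+2$ of an endpoint of $I$. The rates of these moves do not depend on the deck, and they sum to $O(n)$.

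To bound $\Psi_{j,\varphi}(u)$, use the weights $\varphi_s(c)=e^{-a_n(c)(u-s)}\varphi(c)$ at times $s\le u$. This cancels the main term due to picks. The process starts at zero, so the estimates above give
\[
M_j\le C_j\log^2n\,\big(D\log^4n+n^{-2\alpha}(M_{j+1}+M_{j+2})\big).
\]
We also have the trivial bound $M_j\le C_jn^2$. Iterating $\lceil1/\alpha\rceil$ times yields $M_0\le D(\log n)^C$.
\end{proof}

\section{Concluding arguments}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:surv}, the mixing time is at least $(\max_i\theta_i/q_i-o(1))\log n$. If $T$ is larger than this maximum, then $\gamma<q$. In that case, take the eigenfunction $f$ from Lemma~\ref{lem:gap}, and apply Lemma~\ref{lem:wilson} with $b_c$ proportional to $\overline{f(c)}$. This proves the lower bound.

For the upper bound, fix $\varepsilon_0>0$, and take $\delta$ from Proposition~\ref{pro:low} and $c_\delta$ from Lemma~\ref{lem:high}. Let $\mu_t$ be the law of the walk started at the identity. Put
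\[
s=\varepsilon_0\log n,\qquad t=(T+\varepsilon_0)\log n,\qquad \zeta=c_\delta T.
\]
By Lemma~\ref{lem:ent}, the mean of $\log(N!\mu_s)$ under $\mu_s$ is $o(n\log n)$. The mean of its negative part is at most one. Let $\nu$ be the restriction of $\mu_s$ to the set where $N!\mu_s\le e^{\zeta n\log n}$. By Markov's inequality, $\nu$ has mass $|\nu|=1-o(1)$. It therefore suffices to show that $\mu_t*\nu$ is close to $|\nu|\pi_G$, where $\pi_G$ is uniform on $G$.

By Cauchy--Schwarz and Plancherel's formula on $S_N$,
\begin{equation}\label{eq:planch}
\big\|\mu_t*\nu-|\nu|\pi_G\big\|_1^2\le\sum_\lambda d_\lambda\|\hat\mu_t(\lambda)\hat\nu(\lambda)\|_{\HS}^2,
\end{equation}
where the sum is over the representations that are nontrivial on $G$. If $G=A_N$, then $\lambda$ and $\lambda'$ contribute equally.

For $\lambda_1\ge N-\delta n$, we use $\|\hat\nu(\lambda)\|\le1$. These terms, and their conjugates if $G=A_N$, sum to $o(1)$ by \eqref{eq:young} and Proposition~\ref{pro:low}(b). For the other terms, Lemma~\ref{lem:high} gives $\|\hat\mu_t(\lambda)\|\le e^{-c_\delta nt}$. Their sum is at most
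\[
e^{-2c_\delta nt}\,N!\sum_g\nu(g)^2\le\exp(-2c_\delta nt+\zeta n\log n)=o(1).
\]
So the distance from stationarity tends to zero at time $(T+2\varepsilon_0)\log n$. Undoing the time change completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GHS}]
Each $\sigma$ in the support of $\mu$ gives a move type with constant density $\mu(\sigma)$. In (a), it is an insertion with a slot in every stack. In (b) and (c), it is an insertion and an exchange, respectively, with slots in the stacks that $\sigma$ moves.

In every case, $L$ acts as $U-I$ on functions that are constant on stacks. It acts as $-q_i$ on mean-zero functions supported in stack $i$, where $q_i=1$ in (a) and $q_i=1-U(i,i)$ otherwise. Hence $\gamma=\min\{\gamma_U,q\}$, and (a)--(c) follow from Theorem~\ref{thm:main}.

For (d), we must show cutoff at $(2\gamma)^{-1}\log n$. Let $Y$ be the Young subgroup that preserves the initial colouring. We repeat the proof of the upper bound with $t=(1/(2\gamma)+\varepsilon_1)\log n$ and $\zeta=c_\delta/(2\gamma)$, where $\varepsilon_0$ is small in terms of $\varepsilon_1$. In \eqref{eq:planch}, the matrix $\hat\mu_t(\lambda)$ is now preceded by the projection onto $Y$-invariant vectors. This projection vanishes if $\lambda$ has more than $d$ rows, which removes the terms with $\lambda_1'\ge N-\delta n$.

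The high levels are bounded as before. The $Y$-invariant part of $\cV_k$ has dimension at most $d^k$. By Proposition~\ref{pro:low}(a), the low levels therefore contribute at most
\[
\sum_{k\ge1}\big(Cne^{-2(\gamma-\varepsilon_0)t}\big)^k=o(1).
\]

For the lower bound, $L$ has a Lipschitz eigenfunction $f$ whose eigenvalue has real part $-\gamma$. It can be taken either constant on stacks, or equal to $x-\frac12$ on one stack and zero elsewhere. In both cases, there is a set of $n$ positions on which the sum of $f$ has modulus at least $cn$. Give these cards the first colour, and apply Lemma~\ref{lem:wilson} with $b_c$ the indicator of that colour.
\end{proof}

\end{document}
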